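\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\Sz}{\mathsf{S}}
\newcommand{\Vz}{\mathsf{V}}
\newcommand{\Nz}{\mathsf{N}}
\newcommand{\Hz}{\mathsf{H}}
\newcommand{\Dz}{\mathsf{D}}
\newcommand{\cz}{\mathsf{c}}
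\newcommand{\iz}{\mathsf{i}}
\newcommand{\cox}{\mathsf{h}^\vee}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dirac}{\slashed{\partial}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\hh}{\tfrac12}
\newcommand{\Spin}{\on{Spin}}
\newcommand{\Cas}{\on{Cas}}
\newcommand{\der}{\on{der}}
\newcommand{\tr}{\on{tr}}
\newcommand{\re}{\on{Re}}
\newcommand{\supp}{\on{supp}}

\begin{document}
\sloppy
\title{The Dirac operator of a Hamiltonian loop group space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a proper Hamiltonian loop group space for a compact, simple, simply connected Lie group, pre-quantized at level $k\ge 1$. We construct the $\Spin_c$-Dirac operator of the infinite-dimensional manifold $\M$ itself, for the Sobolev $\frac12$ metric determined by its symplectic form and a compatible complex structure. Positivity of the energy need not be imposed: in any unitary space of sections, the domain of the operator lies in the positive energy part. This follows from a non-abelian version of the characterization of Fock representations by a number operator. We then prove, at every level, that the Dirac operator is essentially self-adjoint and Fredholm on each multiplicity space, and that its index satisfies `quantization commutes with reduction'.
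\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a compact, simple, simply connected Lie group, $LG$ its group of smooth loops, and $\wh{LG}$ the basic central extension. Let $(\M,\omega,\Phi)$ be a Hamiltonian $LG$-space, with proper moment map $\Phi\colon\M\to\A$ to the space of connections on the circle, and let $\LL\to\M$ be a pre-quantum line bundle at level $k\ge1$. Loizides, Meinrenken and Song \cite{lms} completed the tangent bundle to a strongly symplectic Hilbert bundle $\ol T\M$, using loops of Sobolev class $\frac12$ in the orbit directions. An invariant compatible complex structure $J$ then gives a spinor bundle $\Sz$, the Hilbert completion of $\wedge(\ol T^{0,1}\M)^*$. They explain that the quantization of $\M$ ought to come from the Dirac operator on $\LL\otimes\Sz$. Since this operator appeared to be out of reach (see also the introduction to \cite{ls1}), they turn to finite-dimensional substitutes. In this paper we construct the operator and compute its index.

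The formula for the operator is not in doubt. For an $\LL$-valued $(0,q)$-form $s$ it reads
\begin{equation}\label{eq:dirac}
\dirac s=\db s-\sum_a\iota(\ol Z_a)\nabla_{Z_a}s .
\end{equation}
Here $Z_a$ is a unitary basis of $\ol T^{1,0}\M$, while $\db s$ and $\nabla_Zs$ are the components of type $(0,q+1)$ and $(0,q)$ of $d^\LL s$ and $\iota(Z)d^\LL s$. In finite dimensions, \eqref{eq:dirac} is $\db+\db^*$, the $\Spin_c$-Dirac operator up to a factor $\sqrt2$ \cite{dui}. We take $J$ to be \emph{adapted}, that is, locally induced from a cross-section (Definition \ref{def:adapted}). Such structures exist, and lie in the polarization class of \cite{lms}.

The first question is which sections the operator can act on. Let $V_\lambda$ be the irreducible positive energy representations at level $k$. For an arbitrary continuous unitary representation $\Vz$ of $\wh{LG}$ at level $k$, let $\Vz_+$ be the closed span of its subrepresentations isomorphic to some $V_\lambda$. Let $X^a_n$ be the operators representing the loops $x_az^n$, for an orthonormal basis $x_a$ of $\sqrt{-1}\,\g$. Our first result is

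\begin{theorem}\label{th:number}
Every smooth vector $w\in\Vz$ with
\[ \Nz(w):=\sum_{n\ge1}\sum_a\frac1n\,\|X^a_nw\|^2<\infty \]
lies in $\Vz_+$.
\end{theorem}

Finite energy vectors satisfy this condition, so $\Vz$ is a sum of $V_\lambda$'s if and only if the \emph{number operator} $\Nz$ is densely defined. For the canonical commutation relations, the corresponding characterization of Fock representations is due to Dell'Antonio--Doplicher--Ruelle \cite{ddr} and Chaiken \cite{cha}.

By a \emph{$\Vz$-spinor} we mean a smooth invariant section $u$ of the Hilbert bundle $\Vz^*\otimes\LL\otimes\Sz$. It defines an equivariant map $v\mapsto\la u,v\ra$ from $\Vz$ to the sections of $\LL\otimes\Sz$. If $\Vz^*$ is the $L^2$-space of a Haar measure on a completion of the loop group, in the spirit of Pickrell \cite{pic} and Baverez \cite{bav}, then $\Vz$-spinors are sections over the corresponding completion of $\M$. We neither construct nor use such a measure, since the following result holds for every $\Vz$.

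\begin{theorem}\label{th:domain}
Let $u$ be a $\Vz$-spinor. If $\db u$ is again a section of the Hilbert bundle $\Vz^*\otimes\LL\otimes\Sz$, then $u$ takes values in $\Vz_+^*\otimes\LL\otimes\Sz$.
\end{theorem}

It therefore suffices to treat $\Vz=V_\lambda$. The norm of a $V_\lambda$-spinor is an invariant function, which can be integrated over $\M/LG$. This defines a $\mathbb Z_2$-graded Hilbert space $\HH_\lambda$. Let $\Co_\lambda\subset\HH_\lambda$ be the subspace of smooth spinors that decrease rapidly with the energy (Section \ref{subsec:spinors}).

\begin{theorem}\label{th:fredholm}
For $u\in\Co_\lambda$ the series \eqref{eq:dirac} converges, and defines an operator $\dirac_\lambda$ on $\Co_\lambda$. It is essentially self-adjoint in $\HH_\lambda$, and its closure is Fredholm. If $u$ is in the domain of the closure and $\dirac_\lambda u\in\Co_\lambda$, then $u\in\Co_\lambda$.
\end{theorem}

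In particular, $\dirac^+_\lambda\colon\Co_\lambda^+\to\Co_\lambda^-$ has finite-dimensional kernel and cokernel, and these do not involve the inner product. Let $\M_\lambda=\Phi^{-1}(\lambda/k)/LG_{\lambda/k}$ be the reduced space. Let $\on{RR}(\M_\lambda)$ be its Riemann--Roch number, defined in the singular case as in Meinrenken--Sjamaar \cite{ms}.

\begin{theorem}\label{th:index}
For every level $k\ge1$, the harmonic spinors satisfy
\[ \sum_\lambda\big(\dim\ker\dirac_\lambda^+-\dim\ker\dirac_\lambda^-\big)\,V_\lambda=\sum_\lambda\on{RR}(\M_\lambda)\,V_\lambda . \]
\end{theorem}

The right hand side is known to equal the quantizations defined by symplectic cutting \cite{mw,amw}, by twisted $K$-homology \cite{mei}, and by an index on a finite-dimensional transversal \cite{ls1,ls2,loi}. Theorem \ref{th:index} shows that these constructions compute the index of the operator they were designed to replace.

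The closest earlier work is that of Song \cite{son}, on whose Hilbert space our $\HH_\lambda$ is modelled. He builds positive energy into the definition, and proves the Fredholm property for a different operator. That operator is patched together from cubic Dirac operators \cite{fht}, which belong to the $L^2$ metric on $L\g$. Takata \cite{tak} developed an index theory in the case that $G$ is a circle.

For the Sobolev $\frac12$ metric one cannot expect a compact resolvent. Already for a torus, the orbit part of $\dirac^2$ counts bosons and fermions, and its non-zero eigenvalues have infinite multiplicity. We obtain the Fredholm property from a positive commutator, in the manner of Mourre \cite{mou}. The positivity holds at all levels because the Sobolev $\frac12$ metric enters through the positive definite kernel $\min(a,b)/\sqrt{ab}$.

The paper is organized as follows. Section \ref{sec:number} proves Theorem \ref{th:number}, and is independent of the rest. In Section \ref{sec:dirac} we compute the Dirac operator in cross-sections and deduce Theorem \ref{th:domain}. Section \ref{sec:fredholm} establishes the Fredholm property, and Section \ref{sec:index} computes the index. Two appendices contain the facts on Fredholm families and the finite-dimensional estimate used there.

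\section{Number operators for loop groups}\label{sec:number}
For the canonical commutation relations, one finds a vacuum at the bottom of the spectrum of the number operator, because annihilation operators lower its eigenvalues by one. This fails in the non-abelian case, and we proceed in two steps. Truncated Sugawara operators produce vectors on which $\Nz$ is small, and a Bochner formula shows that $\Nz$ has a spectral gap.

\subsection{Notation}
We use the basic inner product, and write $\iz=\sqrt{-1}$ and $[x_a,x_b]=\iz f^{abc}x_c$. Repeated Lie algebra indices are summed. Then $f^{abc}f^{abd}=2\cox\delta^{cd}$, with $\cox$ the dual Coxeter number, and
\[ [X^a_m,X^b_n]=\iz f^{abc}X^c_{m+n}+km\,\delta^{ab}\delta_{m+n,0},\qquad (X^a_n)^*=X^a_{-n}. \]
Put $y_n(w)=\sum_a\|X^a_nw\|^2$. For $R\ge1$ define the quadratic form
\[ \Hz_R=\hh t_0\,y_0+\sum_{m\ge1}t_m\,y_m,\qquad t_0=1,\quad t_m=\min(1,R/m). \]
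Thus $\Hz_1=\hh y_0+\Nz$, while $R=\infty$ would give the Sugawara operator.

Let $\Dz\subset\Vz$ be the completion of the space of smooth vectors with $\Nz(w)<\infty$, for the norm $(\|w\|^2+\Hz_1(w))^{1/2}$. Since $y_{-m}(w)=y_m(w)+km\dim(\g)\|w\|^2$, every $X^a_n$ extends to a bounded map $\Dz\to\Vz$. The commutation relations hold weakly on $\Dz$, hence on any $w\in \Dz$ with $X^a_mw,\,X^b_nw\in\Dz$.

For $g\in\wh{LG}$ we have $g^{-1}X^a_ng=\sum_mg^{ab}_{n-m}X^b_m+c^a_n$, with rapidly decreasing coefficients. Hence $\wh{LG}$ acts on $\Dz$ by bounded operators. Along a one-parameter subgroup $g_t$ the action is strongly continuous, and $\Hz_R(g_t\,\cdot,g_t\,\cdot)$ is a smooth family of bounded forms on $\Dz$.

We will show that if $\Dz\ne0$, then $\Vz$ contains some $V_\lambda$. Applied to $\Vz_+^\perp$, this proves Theorem \ref{th:number}. We may assume that $\Dz$ is dense. Each $\Hz_R$ is then a closed $G$-invariant form with domain $\Dz$, and we use the same letter for the self-adjoint operator. Since $y_0$ is the form of the Casimir operator of $G$, the operator $\Nz$ is self-adjoint on each $G$-isotypical component.

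Put $\Gamma^c_{p,q}=\iz f^{cab}X^a_pX^b_q$, so that $\Gamma_{p,q}+\Gamma_{q,p}=-2\cox X_{p+q}$. A direct calculation gives, for $n\ge1$,
\begin{equation}\label{eq:comm}
\begin{split}
[X_n,\Hz_R]={}&(knt_n+\cox t_0)X_n+(t_0-t_n)\Gamma_{0,n}\\
&-\sum_{m=1}^{n-1}t_m\Gamma_{n-m,m}+\sum_{m\ge1}(t_m-t_{n+m})\Gamma_{-m,n+m}.
\end{split}
\end{equation}
The right hand side is a bounded form on $\Dz$. The formula for $\Nz$ is obtained by taking $R=1$ and $t_0=0$.

\begin{lemma}\label{lem:reg}
If $w$ is in the domain of the operator $\Hz_R$, then $X^a_nw\in\Dz$ for all $n\in\mathbb Z$. If also $\Hz_Rw\in\Dz$, then for $v\in\Dz$ and $n\ge1$,
\[ \Hz_R(X^a_nw,v)=\la X^a_n\Hz_Rw,v\ra-\la[X^a_n,\Hz_R]w,v\ra . \]
\end{lemma}
\begin{proof}
Let $g_t=\exp(t\xi)$ for a polynomial loop $\xi$, and put $\Hz^t=\Hz_R(g_t\,\cdot,g_t\,\cdot)$. Then
\[ \Hz_R(g_tw-w,v)=\la\Hz_Rw,g_{-t}v-v\ra+(\Hz^t-\Hz^0)(w,g_{-t}v). \]
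The right hand side is $O(t)\|v\|_\Dz$. Hence $(g_tw-w)/t$ is bounded in $\Dz$, and converges weakly in $\Dz$ to $\xi w$. Divide by $t$ and pass to the limit.
\end{proof}

\subsection{Truncated energy operators}
\begin{proposition}\label{prop:small}
The infimum of $\Nz(w)$ over unit vectors $w\in\Dz$ is zero.
\end{proposition}
\begin{proof}
Let $R\sigma_R$ be the bottom of the spectrum of $\Hz_R$. The forms $R^{-1}\Hz_R$ decrease pointwise to zero, hence $\sigma_R$ decreases to zero. Put
\[ \eta_R=8\sum_{j\ge1}4^{-j}(\sigma_R-\sigma_{2^{j+1}R}). \]
By telescoping, $\sum_i\eta_{2^i}<\infty$. Therefore $\liminf_{R\to\infty}\eta_R\log R=0$.

Fix $R$, and let $w$ be a unit vector in the spectral subspace of $\Hz_R$ for $[R\sigma_R,R\sigma_R+\eps]$. We write $y_n=y_n(w)$. Below, $o(1)$ refers to $\eps\to0$, and $C$ is independent of $R$. For $R'=2^{j+1}R$ we have
\[ \sum_{R<l\le 2^jR}\frac{y_l}l\le2\Big(\frac{\Hz_R(w)}R-\frac{\Hz_{R'}(w)}{R'}\Big)\le2(\sigma_R-\sigma_{R'}+\eps). \]
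Consequently,
\[ \eta:=\sum_{l>R}R^2y_l/l^3\le\eta_R+o(1). \]

For $n\le R$, formula \eqref{eq:comm} reduces to
\[ [X_n,\Hz_R]=(k+\cox)nX_n+\sum_{m\ge1}(t_m-t_{n+m})\Gamma_{-m,n+m}. \]
With $l=n+m$, the coefficient $t_m-t_l$ vanishes for $l\le R$, and $(t_m-t_l)^2/t_m\le2Rn^2/l^3$ for $l>R$. By Cauchy--Schwarz, the sum paired with $w$ and $v$ is at most $Cn(\Hz_R(v)\,\eta/R)^{1/2}$. Take $v=X^a_nw$ in Lemma \ref{lem:reg}, and put $P=\sum_a\Hz_R(X^a_nw)-R\sigma_Ry_n$. Then $P\ge0$, and
\begin{align*}
P+(k+\cox)ny_n&\le Cn\big((P+R\sigma_Ry_n)\,\eta/R\big)^{1/2}+o(1)\\
&\le P+ny_n+C(n^2/R+n\sigma_R)\,\eta+o(1).
\end{align*}
This shows $y_n\le C\eta_R+o(1)$ for $n\le R$. The modes $n>R$ contribute at most $\sigma_R+\eps$ to $\Nz(w)$. Hence
\[ \Nz(w)\le C\eta_R(1+\log R)+\sigma_R+o(1), \]
which can be made arbitrarily small.
\end{proof}

\subsection{The spectral gap}
The next result is a version of Nakano's identity. For positive energy representations this identity is due to Teleman \cite{tel}, and its term $2\cox$ is the Ricci curvature found by Freed \cite{fre}. Since we have no energy operator, the sums have to be cut off.

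\begin{proposition}\label{prop:gap}
On each $G$-isotypical component, the spectrum of $\Nz$ is contained in $\{0\}\cup[1,\infty)$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the highest weight of the component, and $\theta$ the highest root. Suppose first that $\la\lambda,\theta\ra>k$. If $w\in\Dz$ is a highest weight vector for $G$, and $e_0$ is the Chevalley generator for the affine simple root, then
\[ 0\le\|e_0^*w\|^2=\|e_0w\|^2+(k-\la\lambda,\theta\ra)\|w\|^2 .\]
Thus $\Nz(w)\ge\|w\|^2$, and $\Nz\ge1$ by $G$-invariance.

Now let $\la\lambda,\theta\ra\le k$, and let $w$ lie in a bounded spectral subspace of $\Nz$. For $m,n\ge1$ and $l=m+n$ put
\[ U^{ab}_{m,n}=X^a_mX^b_nw-\tfrac nl\,\iz f^{abc}X^c_lw,\qquad b_{m,n}=\re\la\iz f^{abc}U^{ab}_{m,n},X^c_lw\ra . \]
We have $U^{ab}_{m,n}=U^{ba}_{n,m}$, hence $b_{m,n}=-b_{n,m}$. Moreover,
\begin{gather*}
\sum_{a,b}\|X^a_mX^b_nw\|^2=\|U_{m,n}\|^2-2\tfrac nl\,b_{m,n}+2\cox\tfrac{n^2}{l^2}\,y_l,\\
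\re\la\Gamma^c_{-m,l}w,X^c_nw\ra=\re\la\Gamma^c_{m,n}w,X^c_lw\ra=b_{m,n}-2\cox\tfrac nl\,y_l .
\end{gather*}
Let $\kappa$ be a decreasing Lipschitz function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_n=\kappa(n/M)^2$. Lemma \ref{lem:reg} and the formulas above give
\begin{equation}\label{eq:bochner}
\begin{split}
\sum_n\frac{\chi_n}n&\re\la X^a_n\Nz w,X^a_nw\ra\\
={}&\sum_l\frac{\chi_l}l\Big(\big(k+2\cox\tfrac{l-1}l\big)y_l-\tfrac1l\la\Gamma^c_{0,l}w,X^c_lw\ra\Big)\\
&+\sum_{m,n}\Big(\frac{\chi_n}{mn}\|U_{m,n}\|^2-\Big(\frac{\chi_l}{mn}+\frac{\chi_n-\chi_l}{ml}\Big)b_{m,n}\Big).
\end{split}
\end{equation}
All sums converge absolutely, because $X^a_nw\in\Dz$ and only $n\le 2M$ occurs.

Consider the last line. The terms $\chi_lb_{m,n}/mn$ cancel in pairs. The quantity $(\chi_n-\chi_l)^2/\chi_n$ is at most $Cm^2/l^2$, and is zero for $l\le M$. Since $|b_{m,n}|\le C\|U_{m,n}\|\,y_l^{1/2}$, completing the square bounds the last line from below by
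\[ -C\sum_{l>M}\ \sum_{m+n=l}\frac{mn}{l^4}\,y_l\ \ge\ -C\sum_{l>M}\frac{y_l}l . \]

For the middle line, note that $X^c_lw\otimes x_c\in\Vz\otimes\g^{\mathbb C}$ is of type $\lambda$ for the diagonal action of $G$. Applying $X^a_0\otimes\on{ad}(x_a)$ to this vector gives $\Gamma^c_{0,l}w\otimes x_c$. The possible types of the first factor are $\lambda+\gamma$, with $\gamma$ a weight of $\g$. Comparing Casimir operators, the corresponding eigenvalues are
\[ -\la\lambda+\rho,\gamma\ra-\hh|\gamma|^2-\cox\le\la\lambda,\theta\ra-1\le k-1 . \]
The middle line is therefore at least $\sum\chi_ly_l/l$. Letting $M\to\infty$ in \eqref{eq:bochner}, we obtain $\|\Nz w\|^2\ge\Nz(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:number}]
By Propositions \ref{prop:small} and \ref{prop:gap}, there is an irreducible $G$-module $M_0\subset\Dz$ annihilated by all $X^a_n$ with $n>0$. Define inductively $M_{l+1}=M_l+\sum_{a,n} X^a_nM_l$. Suppose $M_l\subset\Dz$. By the commutation relations, the $X^a_n$ with $n\ge0$ preserve $M_l$, and each of its vectors is killed by all but finitely many of them. Hence $M_l$ is in the domain of $\Hz_1$, and $M_{l+1}\subset\Dz$ by Lemma \ref{lem:reg}.

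The union of the $M_l$ is a unitary highest weight module. It is therefore the space of finite energy vectors of some $V_\lambda$ \cite[Chapter 11]{kac}. This space is locally finite for the $\mathfrak{su}(2)$ subalgebra of each simple affine root, so the resulting isometry $V_\lambda\to\Vz$ intertwines the corresponding subgroups. These generate a dense subgroup of $LG$ \cite[(3.5.3), (5.2.5)]{ps}.
\end{proof}

\section{The Dirac operator for a Hamiltonian $LG$-space}\label{sec:dirac}

\subsection{Cross-sections}
Identify $\A/LG$ with the fundamental alcove $\Al\subset\tf\cong\tf^*$, and let $\mu\colon\M\to\Al$ be the map induced by $\Phi$. We regard affine roots as affine functions on $\tf$. Let $\alpha_0,\dots,\alpha_r$ be the simple ones, and $v_0,\dots,v_r$ the opposite vertices of $\Al$. A `smooth function on $\Al$' means one that comes from a smooth class function on $G$.

For non-empty $S\subset\{0,\dots,r\}$, let $K_S\subset LG$ be the common stabilizer of the $v_i$ with $i\in S$. It is compact and connected. Let $\Al_S$ be the set where $\alpha_i>0$ for all $i\in S$. By the cross-section theorem \cite[Theorem 4.8]{mw}, $Y_S=\Phi^{-1}(K_S\cdot\Al_S)$ is a finite-dimensional symplectic submanifold, and
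\[ \mu^{-1}(\Al_S)=LG\times_{K_S}Y_S . \]
The cross-sections determine $\M$, so nothing is lost by using smooth loops in place of the Sobolev loops of \cite{lms}.

Let $\pp_S$ be the Sobolev $\frac12$ completion of $\kk_S^\perp\subset L\g$. There is an $\omega$-orthogonal splitting $\ol T\M|_{Y_S}=TY_S\oplus\pp_S$. Let $\n_S$ be the span of the root spaces for the positive affine roots that are not roots of $K_S$. The \emph{standard} complex structure on $\pp_S$ has $\n_S$ in type $(1,0)$ and $\ol\n_S$ in type $(0,1)$. Our signs are those of the Borel--Weil theorem: the maximal torus acts on the fiber of $\LL$ at a fixed point $m$ with weight $k\Phi(m)$.

\begin{definition}\label{def:adapted}
An invariant compatible complex structure $J$ on $\ol T\M$ is \emph{$S$-split} over an open subset of $\Al_S$ if it is standard on $\pp_S$ at all points of $Y_S$ above this subset. It is \emph{adapted} if $\Al$ is covered by open sets $U_i\subset\Al_i$ over which $J$ is $i$-split.
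\end{definition}

Since $\pp_S=\sum_{i\in S}\pp_i$, being $S$-split is the same as being $i$-split for all $i\in S$. The following is a variant of the constructions in \cite{mw2,lms}.

\begin{lemma}\label{lem:J}
Given compact sets $C_i\subset\Al_i$, there is a $J$ that is $i$-split near $C_i$ for all $i$.
\end{lemma}
\begin{proof}
The open sets $\Al_S\setminus\bigcup_{i\notin S}C_i$ cover $\Al$. Choose an $S$-split structure over each of them, patch the metrics by a partition of unity, and take the associated compatible complex structure. Near $C_i$, only the sets $S$ containing $i$ contribute.
\end{proof}

Fix an adapted $J$. After rescaling the metric by a constant, its restriction to $\ol\n_S$ at $y\in Y_S$ is $(A_y\,\cdot,\cdot)_{L^2}$, where $A_y=|\partial_{\Phi(y)}|/2\pi$. The operator $A_y$ is a positive \emph{derivation} of the Lie algebra $\ol\n_S$.

Let $f_\alpha$ be an $L^2$-orthonormal basis of $\ol\n_S$ consisting of root vectors of weight $-\alpha$, with imaginary roots repeated according to multiplicity. Put $e_\alpha=-\ol f_\alpha$, and write $[f_\alpha,f_\beta]=\sum c^\gamma_{\alpha\beta}f_\gamma$. By equivariance, pointwise computations may be done at points with $\Phi(y)\in\Al$. At such a point $A_yf_\alpha=a_\alpha f_\alpha$, with $a_\alpha=\alpha(\Phi(y))$.

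\subsection{Spinors}\label{subsec:spinors}
Let $\pi$ denote the representation on $\Vz^*$. Where $J$ is $S$-split, a $\Vz$-spinor is the same as an equivariant section over $Y_S$ of
\[ \LL\otimes\wedge(T^{0,1}Y_S)^*\otimes F_S,\qquad F_S=\Vz^*\otimes\wedge\ol\n_S^{\,*}. \]
Smoothness means that $(g,y)\mapsto\pi(g)u(y)$ is smooth. Put $\pi_\alpha=\pi(f_\alpha)$, so that $\pi_\alpha^*=\pi(e_\alpha)$. Let $\iota_\alpha$ be contraction with $f_\alpha$, and $\eps^\alpha$ the dual exterior multiplication. For the metric at $y$, the operators
\[ \psi_\alpha=a_\alpha^{-1/2}\iota_\alpha,\qquad\psi_\alpha^*=a_\alpha^{1/2}\eps^\alpha \]
are adjoint and satisfy the canonical anticommutation relations. For an endomorphism $b$ of $\ol\n_S$, let $\der(b)=\sum\eps^\alpha\iota(bf_\alpha)$. The Chevalley--Eilenberg differential is
\[ d=\sum\eps^\alpha\pi_\alpha-\hh\sum c^\gamma_{\alpha\beta}\,\eps^\alpha\eps^\beta\iota_\gamma . \]
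It is independent of $y$, but its pointwise adjoint $d^*$ is not.

To integrate invariant functions, we use the Liouville measure of $Y_S$ multiplied by
\[ \delta_S=c_S\,\frac{\prod_\alpha\sin\pi\alpha(\mu)}{\prod_\beta\beta(\mu)} . \]
Here $\alpha$ runs over the positive roots of $G$, and $\beta$ over the positive roots of $K_S$. By the product formula for the sine, $\delta_S$ is the regularized determinant of $A_y$. It is smooth and positive, and for $Z\in TY_S$,
\begin{equation}\label{eq:det}
Z\log\delta_S=\lim_{R\to\infty}\ \sum_{a_\alpha\le R}(A^{-1}ZA)_{\alpha\alpha}.
\end{equation}
For $S\subset S'$, the Liouville measure of $Y_S$ differs from that of $Y_{S'}$ by the volume of $K_S/K_{S'}$, times the product of the positive roots of $K_S$ that are not roots of $K_{S'}$. So the constants $c_S$ can be chosen to make these integrals agree on overlaps.

Now let $\Vz=V_\lambda$, and let $\HH_\lambda$ be the resulting Hilbert space. Let $\wh v_i$ be the sum of $v_i$ and the generator of loop rotations, an element of the affine Kac--Moody algebra $\wh\g$. For $i\in S$ it acts on $F_S$ by an \emph{energy operator} $E_i$. This operator has finite-dimensional eigenspaces, and commutes with $K_S$, $d$ and $d^*$. It does not depend on $S\ni i$, since $\wh v_i$ centralizes $\kk_i$. We shift the rotation generator so that all $E_i\ge2$. On overlaps the $E_i$ commute, and are comparable by \eqref{eq:basic} below.

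Let $\Co_\lambda$ be the space of $u$ such that $E_i^pu$ is smooth over $U_i$, for all $i$ and $p$. These are smooth spinors, since $\wh{LG}$ acts smoothly on the vectors of rapidly decreasing energy \cite{gw,tl}. Let $\Co_\lambda^{\rm fin}$ be the subspace of spinors with bounded energy.

\subsection{The operator in a cross-section}
The order of summation in \eqref{eq:dirac} matters, as it does for Freed's Ricci curvature \cite{fre}. At $m\in\M$, consider the tangent vectors generated by the eigenfunctions of $|\partial_{\Phi(m)}|$ with eigenvalue $>R$. For large $R$, their orthogonal complement is a finite-dimensional complex subspace of $\ol T_m\M$. We sum over a unitary basis of this subspace, and let $R\to\infty$.

Let $D^0=\db_Y+\db_Y^*$ be the Dolbeault--Dirac operator of $Y_S$ with coefficients in $\LL$, tensored with the identity of $F_S$. Let $Z_j$ be a local unitary frame of $T^{1,0}Y_S$.

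\begin{proposition}\label{prop:local}
Where $J$ is $S$-split, we have $\db=\db_Y+d$ for any $\Vz$. On $\Co_\lambda$ the series \eqref{eq:dirac} converges, and
\[ \dirac=D_Y+d+d^*,\qquad D_Y=D^0-\sum_j\iota(\ol Z_j)\,\Theta_j, \]
where $\Theta_j=Z_j\log\delta_S-\der(A^{-1}Z_jA)$. The operator $\dirac$ preserves $\Co_\lambda$ and is symmetric.
\end{proposition}
\begin{proof}
Pull all forms back to $\wh{LG}\times Y_S$. Apply Cartan's formula to the left-invariant vector fields $f_\alpha,\ol f_\alpha$ and to vector fields on $Y_S$. The two kinds commute. Since $\Phi(y)$ annihilates $\pp_S$, the covariant derivative along $\xi\in\pp_S$ acts on $u$ as $\pi(\xi)$. As $\ol\n_S$ is a subalgebra, we get $\db=\db_Y+d$. The terms of \eqref{eq:dirac} involving the $Z_j$ give $\db_Y^*$.

To compute $\nabla_{\ol f_\alpha}$ we need the $(0,1)$-part of $[\ol f_\alpha,f_\beta]$. Its $\ol\n_S$-component is $\sum\ol{c^\beta_{\gamma\alpha}}f_\gamma$, by invariance of the $L^2$ pairing. Its $\kk_S$-component defines a vector tangent to $Y_S$. The equation $d\omega=0$ gives
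\[ \omega([\ol f_\alpha,f_\beta],Z_j)=Z_j\,\omega(\ol f_\alpha,f_\beta), \]
so the $(0,1)$-part of this vector is $-\sum(Z_jA)_{\alpha\beta}\ol Z_j$. Therefore
\[ \nabla_{\ol f_\alpha}=-\pi_\alpha^*-\sum\ol{c^\beta_{\gamma\alpha}}\,\eps^\beta\iota_\gamma+\sum(Z_jA)_{\alpha\beta}\,\eps^\beta\iota(\ol Z_j). \]
We insert this into $-\sum a_\alpha^{-1}\iota_\alpha\nabla_{\ol f_\alpha}$. The first two terms give
\[ \sum a_\alpha^{-1}\iota_\alpha\pi_\alpha^*-\hh\sum(a_\alpha^{-1}+a_\gamma^{-1})\,\ol{c^\beta_{\gamma\alpha}}\,\eps^\beta\iota_\alpha\iota_\gamma . \]
This is $d^*$, because $a_\beta=a_\alpha+a_\gamma$ whenever $c^\beta_{\gamma\alpha}\neq0$. The third term gives $-\sum\iota(\ol Z_j)\Theta_j$, by \eqref{eq:det} and the relation $\iota_\alpha\eps^\beta=\delta_\alpha^\beta-\eps^\beta\iota_\alpha$.

On an energy eigenspace all these sums, except for \eqref{eq:det}, are finite. The number of terms, their norms, and the norms of their derivatives in $y$ grow polynomially with the energy. This gives the convergence, and shows that $\Co_\lambda$ is preserved. Finally, $\Theta_j=H^{-1}Z_jH$ for the weight $H=\delta_S\cdot\wedge(A^{-1})$ defining our inner product. So $D_Y$ is the sum of $\db_Y$ and its formal adjoint.
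\end{proof}

\begin{proof}[Proof of Theorem \ref{th:domain}]
Since $u$ is smooth, $\db_Yu$ is a section of the Hilbert bundle, hence so is $du$. It therefore suffices to consider a smooth vector $w$ in the Hilbert space $\Vz^*\otimes\wedge^q\ol\n_S^{\,*}$ such that $dw$ has finite norm. We show by induction on $q$ that $w$ takes values in $\Vz_+^*$.

For $q=0$ we have $\|dw\|^2=\sum a_\alpha^{-1}\|\pi_\alpha w\|^2$. Hence the vector of $\Vz$ dual to $w$ has $\Nz<\infty$, and Theorem \ref{th:number} applies. For $q>0$, the anticommutator $\{d,\iota_\alpha\}$ is the sum of $\pi_\alpha$ and the action of $f_\alpha$ on $q$-forms. The latter is bounded, since $\on{ad}(f_\alpha)$ is bounded for the Sobolev $\frac12$ norm. So $d\iota_\alpha w$ has finite norm for every $\alpha$, and the induction hypothesis applies to $\iota_\alpha w$.
\end{proof}

\section{The Fredholm property}\label{sec:fredholm}
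From now on $\lambda$ is fixed. We write $O(E^p)$ for a bundle endomorphism that preserves the energy eigenspaces and has norm at most $CE^p$ on them. All estimates are uniform over compact subsets of the charts.

\subsection{Energy estimates}
Take $S=\{i\}$, and drop the index. Then $\wh\g=\ol\n\oplus\lf\oplus\n$. Here $\lf$ is the orthogonal sum of the semisimple algebra $\kk^{\mathbb C}$ and the span of $\wh v$ and the central element. Let $\Cas$ be the Casimir operator of $\kk$ on $F$. We use one or two primes for the contributions of $V_\lambda^*$ and of $\wedge\ol\n^{\,*}$, so that $E=E'+E''$.

The Casimir operator of $\wh\g$ is a scalar on $V_\lambda^*$ \cite[Chapter 2]{kac}. This says that
\begin{equation}\label{eq:casimir}
\sum\pi_\alpha^*\pi_\alpha=(k+\cox)E'-\hh\Cas'+\text{const}.
\end{equation}
Both $\sum\pi_\alpha^*\pi_\alpha$ and $\Cas'$ are non-negative, so both are $O(E)$. The eigenspaces of $\wh v$ on $\ol\n$ have dimension at most $\dim\g$. Hence a form of energy $E$ has degree at most $CE^{1/2}$, and $\kk$ acts on $F$ by operators that are $O(E^{1/2})$. On overlaps, $E_i-E_j$ is the action of $v_i-v_j\in\tf$. We conclude that
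\begin{equation}\label{eq:basic}
E_i-E_j=O(E_i^{1/2}),\qquad\sum_{\alpha(v)\le E}a_\alpha^{-1}\le C\log E,\qquad\Theta_j=O(\log E).
\end{equation}
The last estimate holds because the derivatives of $A$ are bounded and preserve the eigenspaces of $\wh v$. It is valid in every chart $S$.

Multiplication by $\delta_S^{1/2}\wedge(A^{-1/2})$ is equivariant. It replaces our inner product by the one for the Liouville measure and a fixed Hilbert space $F_S$. In this \emph{unitary frame}, $D_Y$ becomes $D^0+O(\log E)$. Sobolev norms on $Y_S$ will be taken in the unitary frame.

\begin{lemma}\label{lem:garding}
For $u\in\Co_\lambda^{\rm fin}$ supported over a fixed compact subset of $U_i$,
\[ \la\Cas u,u\ra\le C\|u\|_{H^1}^2\le C'\big(\|\dirac u\|^2+\|E^{1/4}u\|^2\big). \]
\end{lemma}
\begin{proof}
On equivariant sections, the action of $\kk$ on $F$ is minus the Lie derivative on $Y$. This gives the first inequality. Next, $\{D_Y,d\}=-\sum\iota(\ol Z_j)[\Theta_j,d]$, so
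\[ |\la\{D_Y,d\}u,u\ra|\le C\,\|\log(E)u\|\,(\|du\|+\|d^*u\|). \]
Since $\|\dirac u\|^2=\|D_Yu\|^2+\|du\|^2+\|d^*u\|^2+2\re\la\{D_Y,d\}u,u\ra$, we get
\[ \|D_Yu\|^2\le\|\dirac u\|^2+C\|\log(E)u\|^2. \]
Now use G\aa rding's inequality for $D^0$, whose constant does not depend on the coefficient space.
\end{proof}

\subsection{A positive commutator}
Define a $K_i$-equivariant bundle endomorphism
\[ Q_i=p+p^*,\qquad p=\sum\iota_\alpha\pi_\alpha^* . \]
It commutes with the energy. By Cauchy--Schwarz and \eqref{eq:casimir}, $Q_i=O(E)$.

\begin{proposition}\label{prop:mourre}
The anticommutator $\{\dirac,Q_i\}$ is a bundle endomorphism, and
\[ \{\dirac,Q_i\}\ge kE-\hh\Cas-CE^{3/4}. \]
\end{proposition}
\begin{proof}
Since $p$ does not depend on $y$, we have $\{D_Y,p\}=-\sum\iota(\ol Z_j)[\Theta_j,p]$. The commutator $[\Theta_j,p]$ is a sum $\sum\iota(bf_\alpha)\pi_\alpha^*$, with $\|\iota(bf_\alpha)\|\le Ca_\alpha^{-1/2}$. By \eqref{eq:casimir} and \eqref{eq:basic}, it is $O((E\log E)^{1/2})$. Taking adjoints, the same bound holds for $\{D_Y,p^*\}$.

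Because $A$ is a derivation, $\der(A)$ commutes with the cubic term of $d$. Hence $p^*=\sum a_\alpha\eps^\alpha\pi_\alpha=[\der(A),d]$, and $\{d,p^*\}=0$. It remains to estimate $\{d,p\}+\{d,p\}^*$. We have
\[ \{d,p\}=\sum\pi_\alpha^*\pi_\alpha-\sum c^\alpha_{\gamma\beta}\,\pi_\gamma^*\,\eps^\beta\iota_\alpha+\sum\eps^\beta\iota_\alpha\,\pi([f_\beta,e_\alpha]). \]
The $\n$-component of $[f_\beta,e_\alpha]$ is $\sum c^\alpha_{\gamma\beta}e_\gamma$, and it cancels the second sum. Thus
\[ \{d,p\}=\sum\pi_\alpha^*\pi_\alpha+\sum\sqrt{a_\alpha/a_\beta}\ \psi_\beta^*\psi_\alpha\,\pi\big([f_\beta,e_\alpha]_{\lf\oplus\ol\n}\big). \]
The $\ol\n$-component occurs only for $a_\alpha<a_\beta$. After adding the adjoint, the components in $\ol\n$ and in $\n$ therefore both appear with the coefficient
\[ \kappa_{\alpha\beta}=\frac{\min(a_\alpha,a_\beta)}{\sqrt{a_\alpha a_\beta}}=\int_{\mathbb R}(a_\beta/a_\alpha)^{\iz t}\,d\nu(t),\qquad d\nu(t)=\frac{2\,dt}{\pi(1+4t^2)} . \]
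Here $\nu$ is a probability measure.

The $\lf$-component appears with the coefficient $\sqrt{a_\alpha/a_\beta}+\sqrt{a_\beta/a_\alpha}$. This equals $\kappa_{\alpha\beta}+1$ if $a_\alpha=a_\beta$. Otherwise, a non-zero $\lf$-component is a root vector of $\kk$ of bounded norm, and $|a_\alpha-a_\beta|\le C$. The coefficient is then $\kappa_{\alpha\beta}+1+O(a_\alpha^{-1})$. By \eqref{eq:basic}, the total error is $O(E^{1/2}\log E)$.

Now put $r_t=\sum a_\alpha^{\iz t}\psi_\alpha^*\pi_\alpha$. Then
\[ 0\le\{r_t,r_t^*\}=\sum\pi_\alpha^*\pi_\alpha+\sum(a_\beta/a_\alpha)^{\iz t}\,\psi_\beta^*\psi_\alpha\,\pi([f_\beta,e_\alpha]). \]
Comparing, we find
\[ \{d,p\}+\{d,p\}^*=\int\{r_t,r_t^*\}\,d\nu(t)+\Omega+O(E^{1/2}\log E), \]
where
\[ \Omega=\sum\pi_\alpha^*\pi_\alpha+\sum\psi_\beta^*\psi_\alpha\,\pi([f_\beta,e_\alpha]_\lf). \]
Expand $[f_\beta,e_\alpha]_\lf$ in dual bases of $\lf$. This shows that the second sum is minus the Casimir tensor of $\lf$, acting on $\wedge\ol\n^{\,*}\otimes V_\lambda^*$. Since $V_\lambda^*$ has level $-k$, that sum equals $kE''-\hh(\Cas-\Cas'-\Cas'')$. Together with \eqref{eq:casimir}, this gives
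\[ \Omega=kE+\cox E'-\hh\Cas+\hh\Cas''+\text{const}\ \ge\ kE-\hh\Cas-C. \qedhere \]
\end{proof}

\subsection{Global estimates}\label{subsec:global}
Choose a partition of unity $\varrho_i$ on $\Al$, with $\varrho_i^{1/2}$ smooth and supported in $U_i$. Put
\[ \E=\sum\varrho_iE_i,\qquad Q=\sum\varrho_iQ_i,\qquad\dirac_s=\dirac+sQ, \]
and $\|u\|_{H^1}^2=\sum\|\varrho_i^{1/2}u\|_{H^1}^2$. Near any point we may use the chart $S$ consisting of the indices $i$ with $\supp\varrho_i$ containing that point. In this chart, $\dirac$ and $Q$ preserve the joint eigenspaces of the $E_i$, and on each of these $\E$ is a scalar function. By \eqref{eq:basic},
\begin{equation}\label{eq:commE}
[\dirac_s,f(\E)]=f'(\E)\,[\dirac,\E],\qquad[\dirac,\E]=O(\E^{1/2}).
\end{equation}

\begin{lemma}\label{lem:esa}
For every real smooth function $\phi$ on $\Al$, the operator $\phi\dirac_s\phi$ is essentially self-adjoint on $\Co_\lambda^{\rm fin}$.
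\end{lemma}
\begin{proof}
Let $u$ be in the domain of the adjoint, and let $f\in C_c^\infty(\mathbb R)$ be equal to $1$ near $0$. By \eqref{eq:commE}, $f(\E/R)u\to u$ in the graph norm as $R\to\infty$. A partition of unity reduces us to a compactly supported section of a finite rank bundle over some $Y_i$. Such a section can be approximated using Friedrichs mollifiers, followed by averaging over $K_i$.
\end{proof}

On overlaps, $Q_i-Q_j$ consists of finitely many terms $\pm\iota_\alpha\pi_\alpha^*$ and their adjoints. Since $\sum\varrho_i=1$, it follows that $\sum[\dirac,\varrho_i]Q_i=O(\E^{1/2})$. Lemma \ref{lem:garding} and Proposition \ref{prop:mourre} now give, on $\Co_\lambda^{\rm fin}$,
\begin{align}
\|u\|_{H^1}^2&\le C\|\dirac u\|^2+C\|\E^{1/4}u\|^2,\label{eq:G}\\
2\re\la\dirac u,Qu\ra&\ge\tfrac k2\|\E^{1/2}u\|^2-C\|\dirac u\|^2-C\|u\|^2.\label{eq:M}
\end{align}
Expanding $\|\dirac_su\|^2$, we find $s_0>0$ such that for $0\le s\le s_0$,
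\begin{equation}\label{eq:coercive}
\hh\|\dirac u\|^2+\tfrac{sk}2\|\E^{1/2}u\|^2\le\|\dirac_su\|^2+C\|u\|^2 .
\end{equation}
Put $\|u\|_1^2=\|u\|_{H^1}^2+\|\E^{1/2}u\|^2$. By Rellich's lemma, the unit ball of this norm is precompact in $\HH_\lambda$. By \eqref{eq:G} and \eqref{eq:coercive},
\begin{equation}\label{eq:compact}
\|u\|_1\le C(\|\dirac_{s_0}u\|+\|u\|).
\end{equation}
So $\dirac_{s_0}$ has compact resolvent.

\begin{proposition}\label{prop:family}
The operators $\dirac_s$, $0\le s\le s_0$, are Fredholm, and all have the same index.
\end{proposition}
\begin{proof}
Suppose $u$ lies in the spectral subspace of $\E$ for $[R,4R]$. Then
\[ \re\la\dirac u,Qu\ra\le\re\la\dirac_su,Qu\ra\le CR\,\|\dirac_su\|\,\|u\| . \]
With \eqref{eq:M} and \eqref{eq:coercive}, this gives $\|u\|\le C\|\dirac_su\|$ for large $R$, with $C$ independent of $R$ and $s$.

Choose functions $\chi_n$ supported in $[2^n,2^{n+2}]$, with $|\chi_n'|\le C2^{-n}$ and $\sum\chi_n^2=1$ on $[2,\infty)$. Write $\chi_n=\chi_n(\E)$. By \eqref{eq:commE}, for all $u$ and all $n\ge 0$,
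\begin{equation}\label{eq:dyadic}
\|\chi_nu\|\le C\|\chi_n\dirac_su\|+C2^{-n/2}\sum_{|m-n|\le2}\|\chi_mu\| .
\end{equation}
Summing the squares, we get $\|u\|\le C\|\dirac_su\|+C\|\E^{-1/2}u\|$.

Let $u_n$ be unit vectors converging weakly to zero, with $\dirac_{s_n}u_n$ bounded. For $f\in C_c^\infty(\mathbb R)$, the sequence $f(\E)u_n$ is bounded for $\|\cdot\|_1$, by \eqref{eq:commE}, \eqref{eq:G} and \eqref{eq:coercive}. It therefore tends to zero in $\HH_\lambda$. Hence $\E^{-1/2}u_n\to0$, and $\liminf\|\dirac_{s_n}u_n\|\ge1/C$. Now apply Lemma \ref{lem:stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fredholm}]
Only the regularity statement remains. Suppose $\dirac u\in\Co_\lambda$. Iterating \eqref{eq:dyadic} shows that $\E^pu\in\HH_\lambda$ for all $p$. In a chart, the energy components of $u$ satisfy equations $D^0u_E=(\dirac u)_E-Z_Eu_E$. Here $Z_E$ is an endomorphism, all of whose derivatives grow polynomially in $E$. The interior estimates for $D^0$ show that every local Sobolev norm of $u_E$ decreases rapidly.
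\end{proof}

\section{The index}\label{sec:index}
We cut the alcove into cells, each contained in a single chart. This is the decomposition behind the symplectic cuts of Meinrenken--Woodward \cite{mw}. Instead of cutting the manifold, we make the operator invertible along the walls by a deformation along torus orbits, as in Fujita--Furuta--Yoshida \cite{ffy}. For a real function $f$, let $\cz(f)$ be the sum of exterior multiplication by $\db f$ and its adjoint.

\subsection{Cutting the alcove}
Let $Z_S$ be the central torus of $K_S$. Its Lie algebra is spanned by the $v_j-v_l$ with $j,l\in S$. It acts on $LG\times_{K_S}Y_S$ by $z\cdot[g,y]=[g,zy]$. This action commutes with $LG$, lifts to $\LL$, and preserves $\Phi$ and any $S$-split $J$. It is Hamiltonian, with moment map components $f_{jl}=\la\mu,v_j-v_l\ra$.

Let $\eta_{jl}$ be the corresponding self-adjoint generators on sections. Their spectrum lies in the discrete set $\la\Lambda^*,v_j-v_l\ra$, where $\Lambda^*$ is the weight lattice. On $V_\lambda$-spinors, invariance gives $\eta_{jl}=E_l-E_j$.

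Choose $\zeta$ in the interior of $\Al$ with two properties. First, no $k\la\zeta,v_j-v_l\ra$ with $j\neq l$ lies in this discrete set. Second, for every $S$, the projection of $\zeta$ is a regular value of the moment map of $Z_S$ on $Y_S$. By Sard's theorem, almost every $\zeta$ has these properties. Define cells
\[ \Delta_i=\{x\in\Al\mid\la x-\zeta,v_i-v_j\ra\ge0\ \text{ for all }j\}. \]
They cover $\Al$, and no point of $k^{-1}\Lambda^*$ lies on a \emph{wall} $\Delta_j\cap\Delta_l$. For $x\in\Delta_i$, the vector $\zeta-x$ is a non-negative combination of the gradients of the $\alpha_j$, $j\ne i$. Distinct simple roots have non-positive inner products, so $\alpha_i(x)\ge\alpha_i(\zeta)>0$. That is, $\Delta_i\subset\Al_i$.

We may assume that $J$ is $i$-split near $\Delta_i$. Indeed, Lemma \ref{lem:J} provides a structure that is $i$-split near $\Delta_i\cup\supp\varrho_i$. Interpolating the metrics joins it to $J$ by a path $J_t$ that is $i$-split near $\supp\varrho_i$. The isometries $(-J_0J_t)^{1/2}$ identify the spinor bundles and preserve $\E$. The estimates of Section \ref{subsec:global} are uniform in $t$, so the index is constant by Lemma \ref{lem:stable}.

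For $j<l$, let $b_{jl}\ge0$ be a smooth function on $\Al$, equal to $1$ near $\Delta_j\cap\Delta_l$ and supported in a small neighborhood of this wall. Put $b=\sum b_{jl}$, and define the bounded operator
\[ B=\sum_{j<l}b_{jl}\,s_{jl}\,\cz(f_{jl}),\qquad s_{jl}=\on{sign}\big(k\la\zeta,v_j-v_l\ra-\eta_{jl}\big). \]
If the neighborhoods are small enough, then for some $c>0$,
\begin{equation}\label{eq:walls}
s_{jl}(kf_{jl}-\eta_{jl})\ge c\ \ \text{on }\supp b_{jl},\qquad B^2\ge c\,b^2 .
\end{equation}
The first inequality holds by the first property of $\zeta$. For the second, let $S$ consist of the indices of the $b_{jl}$ that are non-zero at a given point. This point is close to $\bigcap_{j\in S}\Delta_j$, where $Z_S$ acts locally freely by the second property of $\zeta$. On the $Z_S$-weight space of weight $\eta$, the vectors $s_{jl}(v_j-v_l)$ all have positive inner product with $k\zeta-\eta$. There are only finitely many sign patterns, so $|\sum b_{jl}s_{jl}(v_j-v_l)|\ge c'b$. The claim follows, since $B^2=\hh|\sum b_{jl}s_{jl}\,df_{jl}|^2$.

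In a chart $S$ containing all indices involved, $s_{jl}$ commutes with $\dirac$ and $Q$. The operator $\cz(f_{jl})$ anticommutes with $d$, $d^*$ and $Q$. By \eqref{eq:tz} and \eqref{eq:basic},
\[ \{D_Y,\cz(f_{jl})\}=c_0(kf_{jl}-\eta_{jl})+O(\log E),\qquad c_0>0 . \]
Together with \eqref{eq:walls}, this gives $\{\dirac_{s_0},B\}\ge-C\E^{1/4}$.

Choose a smooth function $0\le\phi\le1$ on $\Al$ that vanishes near the walls, and equals $1$ where $b\le\frac12$. By Proposition \ref{prop:family}, the compactness of the resolvent of $\dirac_{s_0}$, and Lemma \ref{lem:cutoff},
\begin{equation}\label{eq:cut}
\on{index}\dirac_\lambda=\on{index}(\dirac_{s_0}+B)=\on{index}(\phi\dirac_{s_0}\phi+B).
\end{equation}

\subsection{Reduction to finite dimensions}
The last operator in \eqref{eq:cut} is a direct sum over the cells. Let $Y_i^\circ\subset Y_i$ be the set of points lying over $\Delta_i$ but not over a wall. On this set the operator commutes with $E_i$, so it decomposes further according to the eigenspaces $F_{i,E}$ of $F_i$. Since it is Fredholm, almost all summands are invertible.

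For a finite-dimensional graded representation $F$ of $\wh K_i\subset\wh{LG}$ at level $-k$, let $I_i(F)$ be the index of $\phi D^0\phi+B$ on the invariant sections of
\[ \LL\otimes\wedge(T^{0,1}Y_i^\circ)^*\otimes F . \]
Here $B$ is defined by the same formula, using the actions of the $Z_S$ on $Y_i$ and the trivial action on $F$. In the unitary frame, the summand for $F_{i,E}$ differs from this operator by $\phi^2$ times a bounded endomorphism. By Lemma \ref{lem:cutoff},
\[ \on{index}\dirac_\lambda=\sum_i\sum_EI_i(F_{i,E}). \]

Let $U_\nu$ denote the irreducible representation of $\wh K_i$ at level $k$ with highest weight $\nu$. By the Weyl--Kac formula \cite[Chapter 10]{kac}, the graded character of $F_i$ is
\[ \sum_w(-1)^{l(w)}\,U_{w\bullet\lambda}^* . \]
Here $\bullet$ is the $\rho$-shifted action of the affine Weyl group, and the sum is over those $w$ for which $w\bullet\lambda$ is dominant for $K_i$. Each term lies in a single energy level. The weight $w\bullet\lambda$ lies in $k\Al$ only for $w=1$, and $\lambda/k$ lies in exactly one cell. Theorem \ref{th:index} is therefore a consequence of the following result.

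\begin{proposition}\label{prop:finite}
The index $I_i(U_\nu^*)$ equals $\on{RR}(\M_\nu)$ if $\nu/k\in\Delta_i$, and is zero otherwise.
\end{proposition}

The proof uses two known facts about a pre-quantized Hamiltonian $K$-manifold $N$, with moment map $\Psi$ and $\Psi^{-1}(0)$ compact. Let $N'$ be a relatively compact invariant neighborhood of $\Psi^{-1}(0)$, whose closure contains no other critical points of $|\Psi|^2$. The Dolbeault symbol, pushed by the Kirwan vector field, is transversally elliptic on $N'$.
\begin{enumerate}
\item The invariant part of its index is the Riemann--Roch number of $\Psi^{-1}(0)/K$. See Paradan \cite{par}, \cite[Section 2.3]{par2}, and Paradan--Vergne \cite[Section 12]{pv}.
\item Its index is the $L^2$-index of the Dirac operator for a complete invariant metric on $N'$, deformed by Clifford multiplication with an admissible multiple of the Kirwan vector field. See Braverman \cite{bra}.
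\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Let $\Orb$ be the $K_i$-orbit of $\nu/k$, with the opposite symplectic structure. Its Dolbeault--Dirac operator at level $k$ has kernel $U_\nu^*$, in degree zero. On each non-zero eigenspace of its square, the even and odd parts are isomorphic.

Let $N=Y_i^\circ\times\Orb$, with moment map $\Psi(y,\xi)=\Phi(y)-\xi$ and Dolbeault--Dirac operator $D$. The tori $Z_S$ act on the first factor, and preserve $\Psi$. Decomposing into eigenspaces on $\Orb$ and using Lemma \ref{lem:cutoff}, we see that $I_i(U_\nu^*)$ is the index of $\phi D\phi+B$ on the invariant sections over $N$.

Choose a function $0\le\chi\le1$ on $\Al$, equal to $1$ where $b\le\frac18$ and to $0$ where $b\ge\frac14$. Put
\[ B'=B+\chi\,\cz(\hh|\Psi|^2). \]
Since $\phi=1$ on $\supp\chi$, replacing $B$ by $B'$ does not change the index.

We have $|\Psi|\ge|\mu-\nu/k|$. If $\nu/k\notin\Delta_i$, then $|\Psi|$ is bounded away from zero. If $\nu/k\in\Delta_i$, then $b=0$ near $\Psi^{-1}(0)$. In either case we can choose $\eps>0$ such that $b=0$ near $\{|\Psi|\le\eps\}$, and $|\Psi|^2$ has no critical points with $0<|\Psi|\le\eps$. In the first case we take this set to be empty.

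The operator $B'$ is invertible near the hypersurface $|\Psi|=\eps$. Modify $\phi$ in a small neighborhood of the hypersurface, to a function $\phi'$ that vanishes there exactly on the hypersurface. By Lemma \ref{lem:cutoff},
\[ I_i(U_\nu^*)=\on{index}(\phi'D\phi'+\tau B')\qquad\text{for all }\tau>0 . \]
The operator $\phi'D\phi'$ is unitarily equivalent to the Dirac operator for the metric $\phi'^{-4}g$, where $g$ is the given metric. This metric is complete near the hypersurface. So our operator is the direct sum of its parts over $|\Psi|>\eps$ and over $|\Psi|<\eps$.

\smallskip
\emph{The outer part is invertible for large $\tau$.} Localizing with a fixed quadratic partition of unity changes $\|(\phi'D\phi'+\tau B')u\|^2$ by at most $C\|u\|^2$. We first localize on $\Al$, and then decompose into $Z_S$-weights $\eta$. On each weight space, $B'$ has the form considered in Proposition \ref{prop:tz}, for the group $K_i\times Z_S$. The moment map $\wt\Psi$ is $\Psi$ together with the $f_{jl}-\eta_{jl}/k$, and
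\[ \beta=\Big(\chi\Psi,\ \sum b_{jl}s_{jl}(v_j-v_l)\Big). \]
By \eqref{eq:walls}, $\la\beta,\wt\Psi\ra\ge\chi\eps^2+cb/k$. This is bounded below by a positive constant, independent of $\eta$. The square of the norm is
\[ \|\phi'D\phi'u\|^2+\tau\big\la\phi'^2\big(c_0k\la\beta,\wt\Psi\ra+M\big)u,u\big\ra+\tau^2\|B'u\|^2 , \]
where $B'$ and $M$ depend on $\eta$ only through the signs $s_{jl}$. This expression makes sense for sections that are not invariant, so we may localize again, to small neighborhoods of points. Near a point where $B'$ is invertible, it is at least $(c\tau^2-C\tau)\|u\|^2$. Near any other point we have $\phi'=1$, and it is at least $(c\tau-C)\|u\|^2$ by Proposition \ref{prop:tz}. The closure of the outer region in $Y_i\times\Orb$ is compact, so the claim follows.

\smallskip
\emph{The inner part has index $\on{RR}(\M_\nu)$.} If it is not empty, it is the operator $\phi'D\phi'+\tau\cz(\hh|\Psi|^2)$ on $N'=\{|\Psi|<\eps\}$. Multiply the second term by $w_t=1-t+t\phi'^{-2}$, for $0\le t\le1$. The resulting operators are essentially self-adjoint on compactly supported sections, by completeness. In their squares, the cross term is a bundle endomorphism bounded by $C\tau\phi'w_t$. Near the boundary it is dominated by the potential, which is at least $c\tau^2w_t^2$. So Lemma \ref{lem:stable} applies, by Rellich's lemma.

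For $t=1$ we obtain Braverman's operator for the metric $\phi'^{-4}g$, with a constant multiple of the Kirwan vector field. This multiple is admissible: the squared length of the vector field grows like $\phi'^{-4}$, while its length and the derivative terms in Braverman's condition are $O(\phi'^{-2})$. Since $\Psi^{-1}(0)/K_i=\M_\nu$, facts (1) and (2) complete the proof.
\end{proof}

\appendix

\section{Families of Fredholm operators}
\begin{lemma}\label{lem:stable}
Let $P_t$, $t\in[0,1]$, be odd operators on a graded Hilbert space. Suppose they are essentially self-adjoint on a common domain, on which $t\mapsto P_tu$ is continuous. Suppose there is $c>0$ such that $\liminf\|P_{t_n}u_n\|\ge c$, for all sequences $t_n$ and all sequences of unit vectors $u_n$ in the domain that converge weakly to zero. Then the closures of the $P_t$ are Fredholm, and all have the same index.
\end{lemma}
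\begin{proof}
The hypothesis extends to the closures. By Weyl's criterion, the essential spectra do not meet $(-c,c)$. Let $t_n\to t$, and choose $0<\eps<c$ with $\pm\eps$ not in the spectrum of $P_t$. We have strong resolvent convergence, so the spectral projections $\Pi_n$ of $P_{t_n}$ for $[-\eps,\eps]$ converge strongly to the projection $\Pi$ for $P_t$. Hence, in each parity, the rank of $\Pi_n$ is eventually at least that of $\Pi$.

If it were larger infinitely often, we could choose unit vectors $u_n\in\on{ran}\Pi_n\cap\ker\Pi$. These converge weakly to zero and satisfy $\|P_{t_n}u_n\|\le\eps$, a contradiction. The lemma follows, since the graded rank of $\Pi$ is the index.
\end{proof}

The next lemma is used in two situations. In the first, $P=\dirac_{s_0}$ on $\HH_\lambda$. In the second, $P$ is an operator of Dirac type on the invariant sections of a finite rank bundle over a relatively compact open subset of a manifold. In that case we put $\E=1$, let $\|\cdot\|_1$ be the $H^1$ norm, and require the functions $\phi$ below to have compact support.

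\begin{lemma}\label{lem:cutoff}
Let $B$ be a bounded, odd, self-adjoint operator preserving the core of $P$, with $\{P,B\}\ge-C\E^{1/4}$. Let $0\le\phi\le1$ be a smooth invariant function that commutes with $B$ and satisfies $B^2+\phi^2\ge c>0$. Then $\phi P\phi+\tau B$ is Fredholm for $\tau>0$. Its index is independent of $\tau$ and $\phi$, and does not change if a bounded, odd, self-adjoint endomorphism is added to $P$.
\end{lemma}
\begin{proof}
Essential self-adjointness follows from Lemma \ref{lem:esa}, or from Friedrichs' lemma. The admissible data form a convex set, so it suffices to check the hypothesis of Lemma \ref{lem:stable} along a line segment. Put $P'=\phi P\phi+\tau B$. By \eqref{eq:compact}, or by G\aa rding's inequality, $\|\phi^2u\|_1\le C(\|\phi P\phi u\|+\|u\|)$. On the other hand,
\[ \|P'u\|^2\ge\|\phi P\phi u\|^2-C\|\E^{1/4}\phi^2u\|\,\|u\|+\tau^2\|Bu\|^2 . \]
Let $u_n$ be unit vectors converging weakly to zero, with $P'u_n$ bounded; the parameters may depend on $n$. Then $\phi^2u_n$ is bounded for $\|\cdot\|_1$, and therefore tends to zero in $L^2$. By interpolation, so do $\E^{1/4}\phi^2u_n$ and $\phi u_n$. Hence $\liminf\|P'u_n\|^2$ is bounded below by a positive constant.
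\end{proof}

\section{The Tian--Zhang estimate}
Let $N$ be a finite-dimensional symplectic manifold, with a compatible almost complex structure and a pre-quantum line bundle at level $k$. Let $D=\db+\db^*$. For a real function $f$, let $H_f$ be its complex Hessian, and $\der(H_f)$ the induced derivation on $(0,q)$-forms. Modulo endomorphisms linear in $df$,
\[ \{D,\cz(f)\}=\iz\nabla_{J\on{grad}f}+2\der(H_f)-\tr H_f . \]
Suppose $f$ is a component of the moment map for an action preserving these structures. Let $\eta$ be the corresponding self-adjoint generator on sections. Kostant's formula expresses the covariant derivative through the Lie derivative, and gives (cf.\ \cite[Section 1]{tz})
\begin{equation}\label{eq:tz}
\{D,\cz(f)\}=c_0(kf-\eta)+\der(H_f)-\tr H_f ,
\end{equation}
again modulo endomorphisms linear in $df$. The constant $c_0>0$ depends only on the normalization of the metric.

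Now let $K\times Z$ act, with $K$ compact and $Z$ a torus, and with moment map $\Psi=(\Psi_K,\Psi_Z)$. Given invariant smooth functions $\chi\ge0$ and $\beta_Z\colon N\to\mathfrak z$, put
\[ \beta=(\chi\Psi_K,\beta_Z),\qquad B=\sum\beta^a\cz(\Psi^a). \]
On invariant sections, \eqref{eq:tz} shows that $\{D,B\}=c_0k\la\beta,\Psi\ra+M$. Here $M$ is a bundle endomorphism, which does not change if a constant is added to $\Psi_Z$. The following estimate is due to Tian--Zhang \cite{tz} in the case $\beta=\Psi$.

\begin{proposition}\label{prop:tz}
Let $y\in N$ and $\eps>0$. For all sufficiently large $\tau$, and all sections $u$ supported in a sufficiently small fixed neighborhood of $y$,
\[ \|Du\|^2+\tau\re\la Mu,u\ra+\tau^2\|Bu\|^2\ge-(\eps\tau+C)\|u\|^2 . \]
\end{proposition}
\begin{proof}
Let $\theta=\sum\beta^ad\Psi^a$, so that $B^2=\hh|\theta|^2$. The claim is clear if $\theta(y)\ne0$, so assume $\theta(y)=0$. Then $y$ is fixed by the torus generated by $\beta_0=\beta(y)$. Write $T_yN=T'\oplus T''$, where $T''$ is the fixed subspace of this torus. At $y$,
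\[ \nabla\theta=\on{Hess}\la\Psi,\beta_0\ra+\sum d\beta^a\otimes d\Psi^a . \]
The Hessian is supported on $T'$. Choose the basis of $\kk$ compatibly with $\kk=\kk_{\beta_0}\oplus[\beta_0,\kk]$. The second term then splits as $S+R$. Here
\[ S=\chi\sum_{a\in[\beta_0,\kk]}d\Psi^a\otimes d\Psi^a \]
is non-negative and supported on $T'$. The remainder $R$ is a sum of products of covectors fixed by the torus, so it is supported on $T''$.

Let $H$ be the complex Hessian of $\la\Psi,\beta_0\ra$, and let $S^c\ge0$ be the complex linear part of $S$. By \eqref{eq:tz}, we have $M(y)=M'+M''$, where the two terms act on the forms over $T'$ and $T''$ respectively, and
\[ M'=\der(H+2S^c)-\tr(H+S^c),\qquad\|M''\|\le\hh\|R\|_{\rm tr}. \]
The last bound, by the trace norm, follows from the singular value decomposition of $R$. Diagonalize $H+2S^c$. On the basis form with index set $I$, the eigenvalue of $M'$ is $\tr_IS^c-\tr_{I^c}(H+S^c)$.

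Extend these basis forms to a local unitary frame, and let $u_I$ be the corresponding components of $u$. For any $\delta>0$, the Weitzenb\"ock formula gives
\[ \|Du\|^2\ge\tfrac{1-\delta}2\sum_I\|du_I\|^2-C\|u\|^2 . \]
If $O$ is a real matrix of norm at most one, extended to be constant in a local orthonormal frame, then integration by parts gives
\[ \|du_I\|^2+\tau^2\big\||\theta|u_I\big\|^2\ge\tau\int\on{div}(O\theta)\,|u_I|^2 . \]
For the component $u_I$, choose $O$ as follows. On $T'$ it is the projection onto the complex span of the directions in $I^c$. On $T''$ it is an isometry with $\tr(OR)=\|R\|_{\rm tr}$. Then
\[ \hh\on{div}(O\theta)(y)=\tr_{I^c}(H+S^c)+\hh\|R\|_{\rm tr}. \]
Adding $M(y)$ leaves at least $\tr_IS^c\ge0$. The proposition follows by continuity.
\end{proof}

\end{document}
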